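\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}
\title[Bloch's principle without exceptional discs]{Bloch's principle without exceptional discs, and Kobayashi hyperbolicity in maximal quasi-Albanese dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yamanoi proved that a sequence of holomorphic discs in a subvariety $X$ of a semi-abelian variety has a subsequence which converges modulo a subgroup $B$ and, outside small exceptional discs, approaches the $B$-orbits contained in $\overline X$. We show that no exceptional discs are needed. This answers his question on the null vectors of the Kobayashi--Royden pseudo-metric. The statement fails for finite coverings of tori, but its main consequence survives: every quasi-projective variety of log general type and of maximal quasi-Albanese dimension is pseudo-Kobayashi hyperbolic.
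\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bloch's principle predicts that a degeneracy theorem for entire curves comes from a compactness theorem for maps from the unit disc $\D$. For a semi-abelian variety $A$, the degeneracy theorem is due to Bloch, Ochiai, Kawamata and Noguchi: the Zariski closure of an entire curve in $A$ is a translate of a semi-abelian subvariety (see \cite{NW}). The compactness theorem is due to Yamanoi.

For a semi-abelian subvariety $B\subset A$, let $\varpi_B:A\to A/B$ be the quotient map. If $\overline X$ is the closure of $X\subset A$ in an equivariant compactification $\overline A$, put
$$\Sp_B\overline X=\{x\in\overline A;\ x+B\subset\overline X\}.$$
We write $\D(s)=\{|z|<s\}$. Convergence of holomorphic maps is always locally uniform.

\begin{thm}[{Yamanoi \cite[Thm 1.2]{Y}}]\label{thm:Y}
Let $X\subsetneq A$ be a closed subvariety and let $f_n\in\Hol(\D,X)$. After passing to a subsequence, there is a semi-abelian subvariety $B\subsetneq A$ such that:
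\begin{enumerate}
\item $\varpi_B\circ f_n$ converges in $\Hol(\D,A/B)$.
\item Given $\overline A$, a neighbourhood $U$ of $\Sp_B\overline X$, $s<1$ and $\gamma>0$, the set $\D(s)\setminus f_n^{-1}(U)$ is covered, for large $n$, by discs whose radii sum to less than $\gamma$.
\end{enumerate}
\end{thm}

The exceptional discs in (2) were removed in \cite[Cor. 14.1]{Y} when $A$ is compact. That argument uses that $\Sp_BX$ is the inverse image of a closed subset of $A/B$, which has no analogue on the boundary of $\overline A$. Our main theorem removes them in general.

\begin{thm}\label{thm:main}
Let $X\subsetneq A$ be a closed subvariety of a semi-abelian variety and let $f_n\in\Hol(\D,X)$. After passing to a subsequence, there is a semi-abelian subvariety $B\subsetneq A$ such that:
\begin{enumerate}
\item $\varpi_B\circ f_n$ converges in $\Hol(\D,A/B)$.
\item For every equivariant compactification $\overline A$, every neighbourhood $U$ of $\Sp_B\overline X$ and every $s<1$, we have $f_n(\D(s))\subset U$ for all large $n$.
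\end{enumerate}
\end{thm}

We give two applications. The first concerns the Kobayashi--Royden pseudo-metric
$$F_X(v)=\inf\{1/R;\ f\in\Hol(\D,X),\ f(0)=x,\ f'(0)=Rv,\ R>0\}.$$

\begin{cor}\label{cor:royden}
Let $X\subset A$ be a closed subvariety, $x\in X$ and $v\in T_xA=\operatorname{Lie}A$. Then $F_X(v)=0$ if and only if the entire curve $\zeta\mapsto x+\Exp(\zeta v)$ lies in $X$.
\end{cor}

Yamanoi proved this for compact $A$ and asked about the general case \cite[Thm 1.5, Rem. 14.4]{Y}. Eremenko, Xu and Zhang \cite{EXZ} recently settled the case of smooth subvarieties of tori.

The second application concerns Borel's identity.

\begin{cor}\label{cor:cartan}
Let $f_{1,n},\dots,f_{p,n}$ be zero-free holomorphic functions on $\D$ with sum $0$. After passing to a subsequence, there are disjoint non-empty sets $I_1,\dots,I_q\subset\{1,\dots,p\}$, $q\ge1$, with union $I$, such that:
\begin{enumerate}
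\item For $i,j\in I_k$, the ratio $f_{i,n}/f_{j,n}$ converges to a zero-free function, and $\sum_{i\in I_k}f_{i,n}/f_{j,n}\to0$.
\item For $i\notin I$, we have $|f_{i,n}|/\max_{j\in I}|f_{j,n}|\to0$ locally uniformly on $\D$.
\end{enumerate}
\end{cor}

In \cite[Thm 1.7]{Y}, which sharpens Cartan's theorem \cite{Ca}, assertion (2) holds outside exceptional discs. The modified Cartan conjecture, proved in \cite{EXZ}, partitions all the indices, but only on a smaller disc.

Next we go beyond subvarieties. The theorem on entire curves extends to varieties finite over $A$ \cite{NWY07}. One might therefore expect Theorem \ref{thm:main} to extend as well, with $\Sp_B$ replaced by the union of the lifts of translates of $B$. This is false, even if exceptional discs are allowed.

\begin{thm}\label{thm:ex}
There are a finite morphism $a:X\to\mathbb G_m^3$, maps $f_n\in\Hol(\D,X)$, and an arc in $\D$ which all $f_n$ send into one compact subset of $X$, with the following property. If $\varpi_B\circ a\circ f_n$ has a convergent subsequence, then no translate of $\Exp:\operatorname{Lie}B\to B$ lifts holomorphically to $X$.
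\end{thm}

Nevertheless, the hyperbolicity obtained from Theorem \ref{thm:Y} holds for all generically finite morphisms. Let $d_X$ be the Kobayashi pseudo-distance. Let $\Sp(X)$ be the Zariski closure of the union of the positive-dimensional closed subvarieties of $X$ which are not of log general type. Recall that $X$ is \emph{taut modulo} $Z$ if every sequence $f_n$ in $\Hol(\D,X)$ either has a convergent subsequence, or satisfies $f_n(K)\cap L=\emptyset$ for large $n$ whenever $K\subset\D$ and $L\subset X\setminus Z$ are compact.

\begin{thm}\label{thm:kob}
Let $X$ be a quasi-projective variety and let $a:X\to A$ be a morphism to a semi-abelian variety with $\dim a(X)=\dim X$.
\begin{enumerate}
\item If $X$ is of log general type, there is a Zariski closed $Z\subsetneq X$ such that $d_X(x,y)>0$ whenever $x\notin Z$ and $y\ne x$. Moreover, if $f_n\in\Hol(\D,X)$ and $f_n(0)\to x\notin Z$, then $a\circ f_n$ has a convergent subsequence.
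\item If $a$ is affine and has finite fibres, for instance if $a$ is finite, then the conclusions of (1) hold with $Z=\Sp(X)$, and $X$ is taut modulo $\Sp(X)$.
\end{enumerate}
\end{thm}

Lang conjectured that varieties of general type are pseudo-Kobayashi hyperbolic \cite[Ch. VIII]{La}. Assertion (1) proves this, in logarithmic form, in maximal quasi-Albanese dimension. The earlier results for this class are the following.

The degeneracy of entire curves was proved in \cite{NWY07,Y15} and, in full generality, by Cadorel, Deng and Yamanoi \cite{CDY}. They also show that $\Sp(X)\neq X$ for smooth $X$ as in (1). Pseudo-Kobayashi hyperbolicity was known for subvarieties of $A$ \cite{Y19,Y} and for complements of ample divisors in abelian varieties \cite{Y22}. For surfaces there is also McQuillan's general form of Bloch's principle \cite{McQ}. To our knowledge, Theorem \ref{thm:kob} is new in higher dimension already for ramified coverings of abelian varieties. It also applies to the complement in $\mathbb P^N$ of a simple normal crossing divisor with $N+1$ components and degree at least $N+2$.

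We do not decide whether Theorem \ref{thm:main} extends to finite coverings of \emph{compact} $A$, and our proofs give no effective constants.

The proofs do not use Theorem \ref{thm:Y}. We regard a sequence of discs of size $e^\ell$ as a single point of $A$ over a differential field. The field consists of functions of size $\exp(\ell^{O(1)})$ modulo much smaller ones, in the manner of Robinson's asymptotic numbers. The point turns out to be the generic point of a translate of a subgroup. Several ingredients are borrowed. Lemma \ref{lem:fac} is a form of the Bloch--Cartan lemma \cite{Ca}. The algebraic part of Proposition \ref{pro:gen} is Kolchin's theory of $G$-primitives \cite{Ko}. The auxiliary section in Section \ref{sec:mp} adapts the estimate for subvarieties of codimension two in \cite{Y04,NWY08}, which was applied to ramification in \cite{NWY07}. Theorem \ref{thm:ex} is modelled on Eremenko's counterexample to Cartan's conjecture \cite{Er}.

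The paper is organized as follows. Sections \ref{sec:mod} and \ref{sec:gen} construct the field and the generic point. Section \ref{sec:main} proves Theorem \ref{thm:main} and its corollaries. Sections \ref{sec:mp} and \ref{sec:kob} prove Theorem \ref{thm:kob}, and Section \ref{sec:ex} proves Theorem \ref{thm:ex}. Appendix \ref{sec:app} collects facts on semi-abelian varieties.

\begin{conv}
Varieties are irreducible and reduced. A singular variety is of log general type if a resolution is. Over a non-closed field, the term refers to the geometric components. The Lie algebras of $A,B,C$ are $\mathfrak a,\mathfrak b,\mathfrak c$, and $\Exp$ is the exponential map. A \emph{form} is a homogeneous polynomial.
\end{conv}

\section{Moderate functions}\label{sec:mod}

\begin{conv}
Choose a non-principal ultrafilter on $\mathbb N$. In Sections \ref{sec:mod}--\ref{sec:mp}, numbers, points and holomorphic maps are sequences, whose index $n$ is usually suppressed. A relation is asserted for a set of $n$ belonging to the ultrafilter, and limits are taken along the ultrafilter. Objects independent of $n$ are called \emph{fixed}. Complex varieties, degrees of forms and orders of derivatives are fixed. The letters $c,c'$ denote fixed positive constants, which may change at each occurrence.
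\end{conv}

Let $\ell\to\infty$ be given. A number $x$ is \emph{moderate} if $|x|\le e^{\ell^c}$ for some $c$, and \emph{negligible} if $|x|\le e^{-\ell^c}$ for every $c$. A function is moderate or negligible on a set if the supremum of its modulus is. A \emph{radius} is a non-negligible $\rho\in(0,1)$. Put
$$D(\rho)=\{|z|\le\rho\},\qquad \rho^+=\rho(1+\ell^{-3}).$$
Let $\OO_\rho$ be the ring of functions which are holomorphic and moderate on $D(\rho(1+\ell^{-c}))$ for some $c$. By Cauchy's estimate it is stable under $d/dz$.

\begin{lem}\label{lem:fac}
Suppose that $u\in\OO_\rho$ is not negligible on $D(\rho)$. Then there are $c$ and a monic polynomial $\pi$ of degree at most $\ell^c$ such that, on $D(\rho(1+\ell^{-c}))$, the function $u/\pi$ is holomorphic and $\bigl|\log|u/\pi|\bigr|\le\ell^c$.
\end{lem}

\begin{proof}
Put $\rho_j=\rho(1+j\ell^{-c})$. Take $c$ so large that $|u|\le e^{\ell^c}$ on $D(\rho_3)$ and $|u(z_0)|\ge e^{-\ell^c}$ for some $z_0\in D(\rho)$. The Green function of $D(\rho_3)$ with pole $z_0$ is at least $\ell^{-3c}$ on $D(\rho_2)$. By the Poisson--Jensen formula, $u$ has at most $2\ell^{4c}$ zeros in $D(\rho_2)$. Let $\pi$ have exactly these zeros.

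On $\partial D(\rho_3)$ we have $|\pi|\ge(\rho\ell^{-c})^{\deg\pi}$, so $u/\pi$ is moderate on $D(\rho_3)$. It is zero-free on $D(\rho_2)$ and not negligible at $z_0$. The Harnack constant of $D(\rho_1)$ in $D(\rho_2)$ is bounded by a power of $\ell$. This gives the lower bound on $D(\rho_1)$.
\end{proof}

We call the roots of $\pi$ the \emph{roots} of $u$. Let $d_u(z)$ be the minimum of $\rho$ and the distance from $z$ to the roots. After increasing $c$, the lemma and the Borel--Carath\'eodory inequality give
\begin{equation}\label{eq:low}
|u|\ge e^{-\ell^c}d_u^{\,\ell^c},\qquad |(u'/u)^{(j)}|\le\ell^{c_j}d_u^{-j-1}\qquad\text{on }D(\rho(1+\ell^{-c})).
\end{equation}
Given finitely many such functions, every interval of length $\rho\ell^{-c}$ contains the radius of a circle centred at $0$ whose distance from all their roots is at least $\rho\ell^{-c'}$. We call such a circle \emph{good}.

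Every disc of non-negligible radius contains a smaller such disc at non-negligible distance from the roots. Hence \eqref{eq:low} implies an identity principle. If $u\in\OO_\rho$ is negligible on a disc of non-negligible radius in $D(\rho)$, then it is negligible on some $D(\rho(1+\ell^{-c}))$.

It follows that the negligible functions form a prime ideal of $\OO_\rho$, stable under $d/dz$. Denote the quotient by $R_\rho$. Then $R_\rho\subset R_{\rho'}$ for $\rho'\le\rho$, and
$$K=\Frac\bigcup_\rho R_\rho$$
is a field containing $\C$, with the derivation $\partial=d/dz$.

\begin{lem}\label{lem:zeros}
Let $u\in\OO_\rho$ be non-negligible, let $l$ be a fixed integer, and let $\varepsilon_1$ be a radius. There is a radius $\varepsilon_2$ with the following property. If $\zeta\in D(\rho)$ and $|u^{(j)}(\zeta)|\le\varepsilon_2$ for $0\le j<l$, then $u$ has at least $l$ zeros in $|z-\zeta|<\varepsilon_1$.
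\end{lem}

\begin{proof}
We may assume $\varepsilon_1\le\rho\ell^{-c}$, with $c$ as in Lemma \ref{lem:fac}. Let $\pi_1$ be the monic polynomial whose roots are the zeros of $u$ in this disc, and put $m=\deg\pi_1$. By Lemma \ref{lem:fac}, $\pi_1/u$ is moderate on $|z-\zeta|\le\varepsilon_1/2$, uniformly in $\zeta$. If $m<l$, differentiating $\pi_1=(\pi_1/u)u$ exactly $m$ times gives $1\le e^{\ell^{c'}}\max_{j<l}|u^{(j)}(\zeta)|$.
\end{proof}

\begin{lem}\label{lem:rem}
Let $P,Q\in\OO_{\rho^+}$, with $Q$ non-negligible. Suppose that, for some $c$, we have $|P/Q|\le e^{\ell^c}$ at every point of $D(\rho^+)$ where $Q$ is not negligible. Then the element $P/Q$ of $K$ belongs to $R_\rho$.
\end{lem}

\begin{proof}
Take a good circle for $Q$ with radius in $[\rho(1+\ell^{-4}),\rho^+]$. The Cauchy integral $\psi$ of $P/Q$ over this circle belongs to $\OO_\rho$. Choose a disc $D_1\subset D(\rho)$ of non-negligible radius at non-negligible distance from the roots of $Q$.

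For a small radius $\varepsilon$, let $\Omega$ be the union of the $\varepsilon$-discs about the roots inside the circle. By \eqref{eq:low}, $|P/Q|\le e^{\ell^c}$ on $\partial\Omega$. On $D_1$, the difference $P/Q-\psi$ is a Cauchy integral over $\partial\Omega$. So it is bounded by $e^{\ell^{c'}}\varepsilon$, with $c'$ independent of $\varepsilon$. As $\varepsilon$ is an arbitrary small radius, $P-Q\psi$ is negligible on $D_1$, hence zero in $K$.
\end{proof}

\section{Holomorphic discs as generic points}\label{sec:gen}

\subsection{Points over $K$}
Let $\overline A\subset\mathbb P^\nu$ be a smooth projective equivariant compactification, and let $\theta=(\theta_0,\dots,\theta_\nu)$ be the entire functions of Lemma \ref{lem:theta}. Let $V$ be a holomorphic map into $\mathfrak a$ with $|V|\le\ell^c$ on $D(\rho(1+\ell^{-c}))$. By that lemma, $\theta_j(V)\in\OO_\rho$, and some form vanishing on $\partial A$ is non-negligible at $\theta(V)$. Thus $V$ defines a point
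$$\Exp V\in A(\Frac R_\rho).$$

Polynomial identities among holomorphic functions and their derivatives persist in $K$. Hence this point is independent of $\overline A$, additive in $V$, and compatible with homomorphisms. Its logarithmic derivative is $V'$. Here the \emph{logarithmic derivative} of $\gamma\in A(K)$ is the tangent vector $\partial\gamma$, translated to $\mathfrak a\otimes K$.

\begin{lem}\label{lem:ld}
Suppose that $u\in\mathfrak a\otimes\OO_\rho$ represents the logarithmic derivative of a point $\gamma\in A(\Frac R_\rho)$. Then $\rho|u|\le\ell^c$ on $D(\rho)$.
\end{lem}

\begin{proof}
Take $\phi_i$ and $A^\circ$ from Lemma \ref{lem:forms}. Translating by a fixed point, we may assume $\gamma\in A^\circ$. Write $\phi_i(\gamma)=a_i/b_i$ with non-negligible $a_i,b_i\in\OO_\rho$. For each invariant one-form $\omega$, the element $\omega(u)$ satisfies a homogeneous monic equation over $\C[a_i'/a_i-b_i'/b_i]$.

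Clear denominators, and evaluate on a good circle for the $a_i,b_i$ slightly larger than $\partial D(\rho)$. By \eqref{eq:low}, the equation holds there up to a negligible error, and $|a_i'/a_i|,|b_i'/b_i|\le\ell^c/\rho$. Hence $|\omega(u)|\le\ell^c/\rho$ on this circle. The maximum principle finishes the proof.
\end{proof}

\subsection{The choice of $\ell$}
Let $G$ be a holomorphic map into $\mathfrak a$, and put $M(\rho)=\max_{D(\rho)}|G|$. A pair $(r,\ell)$ is \emph{adapted} to $G$ if $\ell\to\infty$, $1/2\le r<1-1/\ell$, and
$$|G(0)|\le\ell,\qquad M(r)=e^\ell,\qquad M(r+1/\ell)\le e^{2\ell}.$$

Such pairs come from Borel's growth lemma. Suppose that $t\ge1/2$, that $\ell_0=\log M(t)\to\infty$, that $|G(0)|\le\ell_0$, and that $G$ is holomorphic on $D(t+2/\ell_0)\subset\D$. Put $r_0=t$ and $r_{j+1}=r_j+1/\log M(r_j)$. As long as $\log M$ at least doubles at each step, the $r_j$ stay below $t+2/\ell_0$. So the doubling stops, and we obtain an adapted pair with $r\ge t$ and $\ell\ge\ell_0$.

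Now let $(r,\ell)$ be adapted. Let $M_1$ be the maximum modulus of a fixed linear image of $G$. The function $\log^+M_1$ is convex in $\log\rho$ and at most $3\ell$ at $r+1/\ell$. Therefore
\begin{equation}\label{eq:dbl}
M_1(\rho^+)\le2\max\{1,M_1(\rho)\}\qquad(\rho\le r).
\end{equation}

A map is \emph{small} on a disc if it is bounded there by some $\ell^c$. Let $B\subset A$ be the smallest semi-abelian subvariety such that $G$ is small modulo $\mathfrak b$ on $D(r)$. It exists because this property passes to the identity component of an intersection. Since $M(r)=e^\ell$, we have $B\ne0$. Choose a fixed linear projection $\Lambda:\mathfrak a\to\mathfrak b$, and write
$$G_1=\Lambda(G-G(0)),\qquad H=G-G_1,\qquad k=\Frac R_r.$$
By \eqref{eq:dbl}, $H$ is small on $D(r^+)$. By the Schwarz lemma, $|G_1(z)|\le ce^{2\ell}|z|$. So we have points
$$h=\Exp H\in A(k),\qquad \xi=\Exp G_1\in B(K).$$

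\subsection{Invariant subsets}
The element $G_1'\in\mathfrak b\otimes R_r$ is an invariant vector field on $B_k$. Let $\delta$ be the sum of this vector field and of $\partial$ acting on coefficients. It is a derivation on $B_k$, and on $\overline B_k$ for every smooth equivariant compactification $\overline B$. Evaluation at $\xi$ carries $\delta$ to $\partial$.

A closed subset is \emph{invariant} if its ideal is stable under $\delta$. In characteristic zero, the zero set of a stable ideal and its irreducible components are invariant.

\begin{pro}\label{pro:gen}
The only non-empty invariant closed subset of $B_k$ is $B_k$. Consequently $\xi$ is the generic point of $B_k$, and every non-empty invariant closed subset of $\overline B_k$ contains a $B$-orbit.
\end{pro}

\begin{proof}
Suppose not. Extend $\partial$ to the algebraic closure $\bar k$, and let $V\subsetneq B_{\bar k}$ be a minimal non-empty invariant closed subset. It is irreducible. The difference map $B\times B\to B$ annihilates the vector field $(G_1',G_1')$. Thus the ideal of $\overline{V-V}$ is stable under $\partial$, and $\overline{V-V}$ is defined over the algebraically closed field $\kappa$ of constants of $\bar k$.

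For a $\kappa$-point $b\in V-V$, the set $V\cap(V+b)$ is non-empty and invariant, so $V+b=V$. Such points are dense in $V-V$. Hence $V$ is a coset of its stabilizer $C\ne B$. The group $C$ is connected, and it is defined over $\C$ because its torsion points are dense.

The image of $V$ is a point of $(B/C)(\bar k)$ with logarithmic derivative $G_1'\bmod\mathfrak c$. The sum of its conjugates is a $k$-point whose logarithmic derivative is a positive integer multiple of $G_1'\bmod\mathfrak c$. By Lemma \ref{lem:ld}, $G_1$ is small modulo $\mathfrak c$ on $D(r)$, and so is $G$. This contradicts the minimality of $B$.

The closure of $\xi$ in $B_k$ is invariant, so it equals $B_k$. Finally, if an invariant subset of $\overline B_k$ meets the orbit of $x\in\overline B(\C)$, its inverse image under $b\mapsto b+x$ is non-empty and invariant. So it contains the orbit.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

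Proposition \ref{pro:gen} controls the largest scale of $G$. The remainder $H$ is so much smaller that errors which are negligible for $G$ can be ignored at the scale of $H$. This permits an induction.

\begin{pro}\label{pro:ind}
Let $1/2\le t<t'<1$, $\beta\in\mathfrak a$ and a linear subspace $E\subset\mathfrak a$ be fixed. Let $G:D(t')\to E$ be holomorphic with $G(0)=0$. Let $s$ be a form with bounded coefficients and limit $s_\infty$. Assume that for some $\lambda\to\infty$ and every $c$,
$$|G|\le e^\lambda,\qquad|s(\theta(\beta+G))|\le e^{-\lambda^c}\qquad\text{on }D(t').$$
Let $C$ be the smallest semi-abelian subvariety such that $G$ is bounded modulo $\mathfrak c$ on $D(t)$. Then $s_\infty(\theta(\beta+v))=0$ whenever $v\equiv\lim G(z)\pmod{\mathfrak c}$ for some fixed $z\in D(t)$.
\end{pro}

\begin{proof}
We use induction on $\dim E$. If $G$ is bounded on $D(t)$, then $C=0$ and we pass to the limit. Otherwise put $t''=(t+t')/2$, and take an adapted pair with $t''\le r<r+1/\ell<t'$. Then $\ell\le\lambda$.

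Let $B$ be as in Section \ref{sec:gen}. Since $G$ is not small, $E\cap\mathfrak b\neq0$. Let $E'$ be a complement of $E\cap\mathfrak b$ in $E$, and choose $\Lambda$ with $\Lambda(E')=0$. Then $H$ takes values in $E'$.

The form $s$ has coefficients in $k$ and vanishes at $\xi+h+\Exp\beta$. By Proposition \ref{pro:gen}, it vanishes on $B_k+h+\Exp\beta$. Thus $s(\theta(\beta+\beta'+H))$ is negligible on $D(r)$ for each fixed $\beta'\in\mathfrak b$. The induction hypothesis applies to $H$, with $t'',\beta+\beta',E',\ell$ in place of $t',\beta,E,\lambda$.

Let $C'$ be the group attached to $H$ on $D(t)$. Then $C\subset B+C'$. So every $v$ in the statement has the form $\beta'+v'$, where $\beta'\in\mathfrak b$ and $v'\equiv\lim H(z)\pmod{\mathfrak c'}$. The assertion follows.
\end{proof}

Suppose that $G:\D\to\mathfrak a$ satisfies $G(0)=0$ and $s(\theta(G))\equiv0$. Then the proposition applies for all $t$. The groups $C$ increase with $t$ and stabilize. We obtain a smallest $C$ modulo which $G$ is locally bounded on $\D$, and
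\begin{equation}\label{eq:van}
s_\infty(\theta(v))=0\quad\text{if }v\equiv\lim G(z)\pmod{\mathfrak c}\text{ for some }z\in\D.
\end{equation}
By a diagonal argument, $G_n\bmod\mathfrak c$ converges along an ordinary subsequence.

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are countably many semi-abelian subvarieties $C\subset A$. By a diagonal argument we may assume that, for each $C$, the sequence $\varpi_C\circ f_n$ either converges or has no convergent subsequence. The first alternative holds for $C=A$. If it holds for $C_1$ and $C_2$, it holds for $(C_1\cap C_2)^0$, because $A/(C_1\cap C_2)^0$ is a finite covering of a closed subgroup of $A/C_1\times A/C_2$. Let $B$ be the smallest group for which it holds. This gives (1).

For (2), we may assume by (A1) that $\overline A\subset\mathbb P^\nu$ is smooth and projective. It suffices to show that $x+B\subset\overline X$ whenever $z_n\to z_\infty\in\D$ and $x_n=f_n(z_n)\to x\in\overline A$ along a subsequence. Composing with a convergent sequence of automorphisms of $\D$, we may assume $z_n=0$. Write $f_n=x_n+\Exp G_n$ with $G_n(0)=0$, and let $C$ be the group in \eqref{eq:van}. It depends only on $G$.

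Near $(0,x)$, the action $A\times\overline A\to\overline A$ is given by bihomogeneous polynomials $\mu=(\mu_0,\dots,\mu_\nu)$ which do not all vanish at $(0,x)$. Choose convergent homogeneous coordinates for the $x_n$. If a form $\sigma$ vanishes on $\overline X$, then $s_n=\sigma(\mu(\,\cdot\,,x_n))$ satisfies $s_n(\theta(G_n))\equiv0$. By \eqref{eq:van} with $z=0$, the form $\sigma$ vanishes at $x+\Exp v$ for small $v\in\mathfrak c$. Hence $x+C\subset\overline X$.

Let $I$ be the isotropy group of $x$. By (A2), $\varpi_I(x_n)$ converges. So $\varpi_{C+I}\circ f_n$ has a convergent subsequence, and $B\subset C+I$. Thus $x+B\subset x+C\subset\overline X$, which proves (2).

Finally, (A3) gives a compactification with $\Sp_A\overline X=\emptyset$. So (2) forces $B\ne A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:royden}]
One implication is clear, and so is the case $X=A$. If $F_X(v)=0$, take $f_n$ with $f_n(0)=x$, $f_n'(0)=R_nv$ and $R_n\to\infty$. In Theorem \ref{thm:main}, assertion (1) gives $v\in\mathfrak b$, and (2) gives $x+B\subset X$.
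\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cartan}]
We may assume that each ratio $f_i/f_j$ either converges to a zero-free function or has no subsequence which does. The first alternative is an equivalence relation. Let $I_1,\dots,I_q$ be the classes on which the sum in (1) tends to $0$. It suffices to prove that $|f_i|/\max_{1\le j\le p}|f_j|\to0$ locally uniformly for $i\notin I$.

Suppose not. After taking a subsequence and composing with automorphisms, $f_j(0)/\max_l|f_l(0)|$ tends to some $\alpha_j$ for each $j$, and $\alpha_i\ne0$. Write $f_j=f_j(0)e^{G_j}$ with $G_j(0)=0$. Apply \eqref{eq:van} to $\mathbb G_m^p\subset\mathbb P^p$ and the linear form $s=\sum_jf_j(0)x_j/\max_l|f_l(0)|$.

Let $J$ be the set of $j$ such that $G_j-G_i$ is locally bounded. Equivalently, the character $x_j/x_i$ is trivial on $C$. By the linear independence of characters,
$$\sum_{j\in J}\alpha_j\lim e^{G_j-G_i}\equiv0.$$
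The $j\in J$ with $\alpha_j\ne0$ form exactly the class of $i$. So $i\in I$, a contradiction.
\end{proof}

\section{Main proposition for the proof of Theorem \ref{thm:kob}}\label{sec:mp}

Let $a:X\to A$ be a morphism from a quasi-projective variety. Let $W\subset A$ be a Zariski closed set such that $a$ is affine and quasi-finite over $A\setminus W$. Let $f\in\Hol(\D,X)$, write $a\circ f=\Exp G$, and let $(r,\ell)$ be adapted to $G$. We use $B,G_1,k,h,\xi,\delta$ from Section \ref{sec:gen}.

\begin{pro}\label{pro:mp}
Let $x_0$ be a scheme-theoretic point of $X$ with $a(x_0)\notin W$. Assume that every Zariski neighbourhood of $x_0$ contains $f(0)$, and that every element of $\OO_{X,x_0}$ is moderate at $f(0)$. Then there is a closed subvariety $Y\subset X_k$ such that:
\begin{enumerate}
\item $\dim Y=\dim B$, and $a$ maps $Y$ dominantly to $h+B_k$.
\item $Y\not\subset Z_k$ for every Zariski closed $Z\subset X$ with $x_0\notin Z$.
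\item If $W_k$ contains no divisor of $h+B_k$, then $Y$ is not of log general type.
\end{enumerate}
\end{pro}

The proof occupies the rest of this section. For (3), we construct a section $\tau$ of a negative line bundle on $Y$ and two coprime forms $p,q$ such that $p\tau$ and $q\tau$ are holomorphic along $f$. Then $p$ and $q$ must have many approximate common zeros along $f$, and an auxiliary section shows that they have few.

\medskip
\emph{Step 1. A ring of holomorphic functions.}
Call a radius $\rho\le r$ \emph{admissible} if $G$ is small on $D(\rho)$. The radius $e^{-3\ell}$ is admissible and $r$ is not. By \eqref{eq:dbl}, if $\rho$ is admissible, then so is $\rho^+$. Put
$$\HH=\bigcap_{\rho\text{ admissible}}R_\rho\subset K.$$
This is a differential ring containing $R_r$. Embed a smooth projective equivariant compactification $\overline A$ in projective space, and denote its coordinates, as well as the functions of Lemma \ref{lem:theta}, by $\vartheta_j$. Then $\vartheta_j(G)\in\HH$, and $1/\|\vartheta(G)\|$ is moderate on every admissible disc. Lemma \ref{lem:rem} gives two facts:
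\begin{itemize}
\item[(a)] $\HH$ is integrally closed.
\item[(b)] If $\psi\in\Frac\HH$ and $\psi\,\vartheta_j(G)^m\in\HH$ for all $j$, then $\psi\in\HH$.
\end{itemize}
Indeed, in both cases the given relations bound $\psi$ by one moderate number wherever its denominator is not negligible.

\medskip
\emph{Step 2. Construction of $Y$.}
Put $\Gamma=\bigoplus_{m\ge0}H^0(X,a^*\OO(m))$. The vector $\vartheta(G)$ trivializes $(a\circ f)^*\OO(1)$, so each homogeneous $\gamma\in\Gamma$ gives a holomorphic function $\gamma(f)$ on $\D$. If $\gamma$ is integral over $\C[\vartheta]$, then $|\gamma(f)|\le c\|\vartheta(G)\|^{\deg\gamma}$, so $\gamma(f)\in\HH$.

By Zariski's main theorem \cite[Tag 03GW]{St}, the map from $X$ to the normalization of $\overline A$ in $X$ is an isomorphism over an open set, whose inverse image is the quasi-finite locus of $a$. Hence there is a homogeneous integral $u\in\Gamma$ such that $X_u=\{u\ne0\}$ is an affine neighbourhood of $x_0$ on which $a$ is quasi-finite, and every $\gamma\in\Gamma$ becomes integral after multiplication by a power of $u$.

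The functions $\vartheta_j^{\deg u}/u$ belong to $\OO_{X,x_0}$, so $u(f)$ is not negligible at $0$. Now $\gamma(f)=(u^m\gamma)(f)/u(f)^m$ is holomorphic. The maximum principle on a good circle for $u(f)$ gives
\begin{equation}\label{eq:gam}
\gamma(f)\in\HH\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

The resulting homomorphism $\C[X_u]\to K$ is a point $\eta\in X(K)$ with $a(\eta)=h+\xi$. Let $Y$ be its closure in $X_k$, and put $F=k(Y)\subset\Frac\HH$. Proposition \ref{pro:gen} gives (1). In particular $F$ is a finite extension of $k(B)=k(\xi)$, and so it is stable under $\partial$. A function in $\C[X_u]$ which is invertible at $x_0$ is not negligible at $f(0)$, so it is non-zero at $\eta$. This gives (2).

From now on, assume that $W_k$ contains no divisor of $h+B_k$ and that $Y$ is of log general type. We derive a contradiction.

\medskip
\emph{Step 3. The section $\tau$ and its first denominator.}
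We map $Y$ to $B_k$ by $a-h$. Call a prime divisor on the normalization of $B_k$ in $F$ \emph{ordinary} if it is unramified over $B_k$ and its valuation has a centre on $Y$. All but finitely many prime divisors are ordinary. Let $\Delta\subset B_k$ be the union of the images of the others.

By (A3), there is a smooth projective equivariant compactification $\overline B$ in which $\overline\Delta$ contains no orbit. Embed $\overline B$ in projective space, in no hyperplane, with coordinates $\theta_i$. Substituting $\theta(G_1)$ turns non-zero forms on $\overline B_k$, and more generally non-zero rational sections of $\OO(m)$ on $Y$, into non-zero elements of $K$.

Let $\widetilde Y$ be a smooth compactification of a resolution of $Y$, with simple normal crossing boundary $D_Y$, which maps to $\overline B_k$. Since $K_{\widetilde Y}+D_Y$ is big, $\OO(m_1(K_{\widetilde Y}+D_Y))\otimes\OO(-1)$ has a non-zero section for some $m_1$. Divide it by $\omega_0^{m_1}$, where $\omega_0$ is the invariant volume form of $B$. We obtain a non-zero rational section $\tau$ of $\OO(-1)$.

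Let $\overline Y$ be the normalization of $\overline B_k$ in $F$. At an ordinary divisor, $\omega_0$ has neither zero nor pole, and the section is regular. At a divisor over $\partial B$, the form $\omega_0$ has exactly a simple pole, and the section has a pole of order at most $m_1$. Hence the poles of $\tau$ on $\overline Y$ are among the non-ordinary divisors.

There are finitely many orbits. So we can choose a form $p$, of degree $b\ge1$, which vanishes on $\overline\Delta$ and does not vanish identically on any orbit. Replacing $p$ by a power, we may assume that $U=p\tau$ is a regular section of $\OO(b-1)$ on $\overline Y$. It satisfies a homogeneous monic equation over $k[\theta]$. Multiplying $p$ and $\tau$ by elements of $R_r$, we may assume that $p$ and this equation have coefficients in $R_r$. By (a), $U\in\HH$.

From now on, $c_0$ denotes fixed constants which do not depend on the admissible radius $\rho$ under consideration. The monic equation shows that every representative of $U$ in $\OO_\rho$ satisfies
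\begin{equation}\label{eq:U}
|U|\le e^{\ell^{c_0}}\|\theta(G_1)\|^{b-1}\qquad\text{on }D(\rho).
\end{equation}

\medskip
\emph{Step 4. A second denominator.}
We claim that there is a form $q$ with coefficients in $R_r$, vanishing identically on no component of $\{p=0\}$, such that $V=q\tau\in\HH$.

By prime avoidance, it suffices to treat one component $\Delta_1$. It meets $B_k$, since it contains no orbit. Let $\Sigma$ be the multiplicative set of forms over $R_r$ which do not vanish identically on $\Delta_1$, and put $\mathcal E=F\cap\Sigma^{-1}\HH$. This ring is stable under $\partial$, is integrally closed in $F$, and contains the local ring $\OO_{\Delta_1}$ of $B_k$.

The integral closure of $\OO_{\Delta_1}$ in $F$ is a semi-local principal ideal domain, and $\mathcal E$ is a localization of it. So $\mathcal E$ is the intersection of the valuation rings $\OO_E$ which contain it, where $E$ runs over prime divisors above $\Delta_1$. Each such $\OO_E$ is a localization of $\mathcal E$, hence stable under $\partial$. We show that $E$ is ordinary.

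Let $t$ be a uniformizer of $\OO_{\Delta_1}$. By Proposition \ref{pro:gen}, $\Delta_1\cap B_k$ is not invariant, so $\partial t$ is a unit. If $t$ lay in the square of the maximal ideal of $\OO_E$, then $\partial t$ would lie in that ideal. Thus $E$ is unramified.

By our assumption on $W$, there is a complex form $\sigma$ on $\overline A$ which vanishes on $W\cup\partial A$ but not identically on $h+\Delta_1$. The functions $\vartheta_j^{\deg\sigma}/\sigma$, evaluated at $h+\xi$, lie in $\OO_{\Delta_1}$. By (b), $1/\sigma(\vartheta(G))\in\Sigma^{-1}\HH$. The open set $\{\sigma\circ a\ne0\}\subset X$ is affine, and its coordinate ring consists of quotients $\gamma/\sigma^m$ with $\gamma\in\Gamma$. By \eqref{eq:gam}, this ring maps into $\mathcal E\subset\OO_E$. So $E$ has a centre on $Y$, and $E$ is ordinary.

For $\theta_i\in\Sigma$, the function $\tau\theta_i$ is regular at every ordinary divisor over $\Delta_1$. Hence $\tau\theta_i\in\mathcal E$, which proves the claim.

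\medskip
\emph{Step 5. The auxiliary section.}
For a form $g$, write $g_i=g/\theta_i^{\deg g}$ on the chart $\{\theta_i\ne0\}$. The common zeros of the $\delta^jp_i$, $j\ge0$, form an invariant subset of $\{p=0\}$. By Proposition \ref{pro:gen} it is empty. So there is a fixed $J\ge1$ such that $p_i,\delta p_i,\dots,\delta^Jp_i$ generate the unit ideal on each chart.

Put $d=\dim B$, and let $\Xi=\{p=q=0\}$ with its reduced structure. Then $\dim\Xi\le d-2$. Let $L_j$ be the $k$-space of forms $g$ of degree $m$ on $\overline B_k$ such that $\delta^{j'}g_i$ vanishes on $\Xi$ for all $i$ and all $j'<j$. For $g\in L_j$, Leibniz's rule shows that the restrictions $\delta^jg_i|_\Xi$ glue to a section of $\OO_\Xi(m)$, which depends $k$-linearly on $g$. Therefore $\dim L_j/L_{j+1}=O(m^{d-2})$ uniformly in $j$, whereas $\dim L_0$ has order $m^d$.

Fix a large $m$ and put $l=2Jm$. We obtain a non-zero $s\in L_l$ with coefficients in $R_r$. By the Nullstellensatz, there are a fixed $\mu$ and a non-zero $w\in R_r$ such that, in each chart ring $R_r[\theta/\theta_i]$,
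\begin{equation}\label{eq:null}
w\in(p_i,\delta p_i,\dots,\delta^Jp_i),\qquad w\,(\delta^js_i)^\mu\in(p_i,q_i)\quad(j<l).
\end{equation}

Choose representatives in $\OO_r$ for $w$ and for all coefficients. Let $P,Q,S$ be the holomorphic functions obtained from $p,q,s$ by substituting $\theta(G_1)$. Regard $p_i,q_i,s_i$ likewise as functions of $z$, so that $\delta$ becomes $d/dz$.

At a point $\zeta\in D(r)$, we always use an index $i$ for which $|\theta_i(G_1(\zeta))|$ is maximal. Then the identities expressing \eqref{eq:null} hold at $\zeta$ with moderate coefficients and negligible errors, uniformly in $\zeta$. Call $\zeta$ \emph{regular} if its distance from the roots of $w$ is at least $e^{-5\ell}$. By \eqref{eq:low} and \eqref{eq:null},
\begin{equation}\label{eq:mult}
|w(\zeta)|\ge e^{-\ell^{c_0}},\qquad\max_{0\le j\le J}|p_i^{(j)}(\zeta)|\ge e^{-\ell^{c_0}}\qquad(\zeta\text{ regular}).
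\end{equation}

\medskip
\emph{Step 6. Reduction to a bound for the order function.}
Let $\langle\cdot\rangle_\rho$ denote the mean over $|z|=\rho$. The function
$$T(\rho)=\langle\log\|\theta(G_1)\|\rangle_\rho-\log\|\theta(0)\|$$
is continuous and non-decreasing, and $T(e^{-3\ell})$ is bounded.

We claim that a radius $\rho\in[e^{-3\ell},r]$ with $T(\rho)\le\ell^c$ is admissible. Let $\chi$ be holomorphic in $|z|<\rho$, with $\operatorname{Re}\chi$ the harmonic extension of the boundary values of $\log\|\theta(G_1)\|$. Then $\Theta=e^{-\chi}\theta(G_1)$ satisfies $\|\Theta\|\le1$ and $\|\Theta(0)\|=e^{-T(\rho)}$. Define $\rho_-$ by $(\rho_-)^+=\rho$. The components of $\Theta$ are homogeneous coordinates of $\xi$ in $R_{\rho_-}$. By Lemma \ref{lem:ld}, $G_1$ is small on $D(\rho_-)$. So $\rho_-$ is admissible, and hence so is $\rho$.

Since $r$ is not admissible, $T(r)$ exceeds every power of $\ell$. Thus for every fixed $c$ there is an admissible $\rho$ with $T(\rho)=\ell^c$. To reach a contradiction, it remains to prove that
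\begin{equation}\label{eq:goal}
T(\rho)\le\ell^{c_0}\qquad\text{for every admissible }\rho\ge e^{-3\ell}.
\end{equation}

\medskip
\emph{Step 7. Jensen's formula.}
Choose once and for all a circle of radius $\rho_0\in[e^{-4\ell},2e^{-4\ell}]$ on which $|P|,|U|,|S|$ lie between $e^{-\ell^{c_0}}$ and $e^{\ell^{c_0}}$. It exists by \eqref{eq:low}, and these bounds do not depend on the representative of $U$.

Let $\rho$ be as in \eqref{eq:goal}. Enlarging it within $[\rho,\rho^+]$, we may assume that $|z|=\rho$ is good for $w$, $P$ and the $\theta_i(G_1)$. Represent $U$ and $V$ in $\OO_{\rho^+}$. Give a point $z$ the weight
$$\log^+\frac{\rho}{\max\{|z|,\rho_0\}}.$$
This weight is at most $4\ell$ and has Lipschitz constant $1/\rho_0$. Write $N(\cdot)$ for the total weight of a finite multiset, or of the zeros of a function. Jensen's formula says that $N(g)=\langle\log|g|\rangle_\rho-\langle\log|g|\rangle_{\rho_0}$. With $T=T(\rho)$, the bound \eqref{eq:U} and the definition of $S$ give
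\begin{equation}\label{eq:up}
N(U)\le(b-1)T+\ell^{c_0},\qquad N(S)\le mT+\ell^{c_0}.
\end{equation}

The points of the circle $|z|=\rho$ are regular. There, \eqref{eq:low} gives $|p_i^{(j)}/p_i|\le e^{4J\ell}$ for $j\le J$, since $\rho\ge e^{-3\ell}$ and every fixed power of $\ell$ is less than $e^{\ell}$. By \eqref{eq:mult}, $|P|\ge e^{-\ell^{c_0}}\|\theta(G_1)\|^b$ on the circle. Hence
\begin{equation}\label{eq:down}
N(P)\ge bT-\ell^{c_0}.
\end{equation}

For a radius $\varepsilon$, let $\mathcal Z_\varepsilon$ be the multiset of zeros of $P$ in $D(\rho)$ at which $|Q|\le\varepsilon$. We claim that
\begin{equation}\label{eq:rou}
N(P)\le N(U)+N(\mathcal Z_\varepsilon)+1.
\end{equation}
Let $\Omega$ be the union of the open discs of a small radius $\varepsilon'$ about the roots of $PV$. Its components have diameter at most $\ell^c\varepsilon'$. Consider those which meet $D(\rho)$. The function $QU-PV$ is negligible on $D(\rho^+)$, while $PV$ is not negligible at any boundary point of such a component. By Rouch\'e's theorem, $QU$ and $PV$ have equally many zeros in it.

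If the component contains a zero of $Q$, then $|Q|\le\varepsilon$ on it, provided $\varepsilon'$ is small enough. Otherwise it contains at least as many zeros of $U$ as of $P$. For small $\varepsilon'$, replacing the latter zeros by the former changes the total weight by less than $1$. This proves \eqref{eq:rou}.

\medskip
\emph{Step 8. The approximate common zeros.}
Put $\rho_1=e^{-4\ell}$ and let $\zeta\in D(r)$ be regular. Since $|G_1'|\le e^{3\ell}$ near $D(r)$, the map $\Exp G_1$ moves a distance tending to $0$ in $\overline B$ on the disc $|z-\zeta|\le\rho_1$. So $p_i$ is holomorphic and bounded by $e^{\ell^{c_0}}$ there.

Suppose that $P$ has $m_0$ zeros in $|z-\zeta|\le t$, where $t\le\rho_1/4$. Dividing out these zeros shows that $|p_i|\le e^{\ell^{c_0}}(8t/3\rho_1)^{m_0}$ on that disc. Cauchy's estimate and \eqref{eq:mult} then give
$$e^{-\ell^{c_0}}\le t^{-J}(8t/3\rho_1)^{m_0}.$$
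This has two consequences, uniformly in the regular point $\zeta$:
\begin{itemize}
\item[(i)] $P$ has at most $\ell^{c_0}$ zeros within distance $\rho_1/4$ of $\zeta$.
\item[(ii)] For a sufficiently small radius $\varepsilon_1$, $P$ has at most $J$ zeros within distance $2\varepsilon_1$ of $\zeta$.
\end{itemize}

The irregular points lie in at most $\ell^{c_0}$ discs of radius $e^{-5\ell}$, whose total area is $o(\rho_1^2)$. They are therefore covered by at most $\ell^{c_0}$ discs of radius $\rho_1/4$ with regular centres. By (i), they contribute at most $\ell^{c_0}$ to $N(\mathcal Z_\varepsilon)$.

At a regular point $\zeta\in\mathcal Z_\varepsilon$, the second relation in \eqref{eq:null} gives $|S^{(j)}(\zeta)|\le e^{\ell^c}\varepsilon^{1/\mu}$ for $j<l$. Here $c$ may depend on $\rho$, but not on $\varepsilon$ or $\zeta$. Choose $\varepsilon_1$ as in (ii), and so small that moving all zeros of $P$ and $S$ by at most $3\varepsilon_1$ changes their total weights by less than $1$. By Lemma \ref{lem:zeros}, we can then choose $\varepsilon$ so that $S$ has at least $l$ zeros in $|z-\zeta|<\varepsilon_1$ for every such $\zeta$.

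Take a maximal set of regular points of $\mathcal Z_\varepsilon$ at mutual distances at least $2\varepsilon_1$. Each of them accounts for at most $J$ points of $\mathcal Z_\varepsilon$ and for at least $l$ zeros of $S$, and no zero of $S$ is counted twice. Together with \eqref{eq:up} and $l=2Jm$, this gives
$$N(\mathcal Z_\varepsilon)\le\frac Jl\,N(S)+\ell^{c_0}\le\frac T2+\ell^{c_0}.$$
Now \eqref{eq:up}, \eqref{eq:down} and \eqref{eq:rou} yield $bT\le(b-1)T+T/2+\ell^{c_0}$. This proves \eqref{eq:goal}, and with it Proposition \ref{pro:mp}. \qed

\section{Proof of Theorem \ref{thm:kob}}\label{sec:kob}

Call $x\in X$ \emph{degenerate} if there are $f_n\in\Hol(\D,X)$ with $f_n(0)\to x$ and $a\circ f_n=\Exp G_n$, where $G_n(0)$ converges and $(G_n)$ is unbounded on some $D(t)$, $t<1$. If $x$ is not degenerate and $f_n(0)\to x$, then $a\circ f_n$ has a convergent subsequence by Montel's theorem.

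\begin{lem}\label{lem:dist}
If $x$ is not degenerate and is isolated in its fibre, then $d_X(x,y)>0$ for all $y\ne x$.
\end{lem}

\begin{proof}
Take a small neighbourhood $U\Subset X$ of $x$, embedded in a Euclidean ball, with $a(x)\notin a(\partial U)$. There are $\varepsilon>0$ and a neighbourhood $U'$ of $x$ such that $f(0)\in U'$ implies $f(\D(\varepsilon))\subset U$. Otherwise we find $f_n(0)\to x$ and $z_n\to0$ with $f_n(z_n)\in\partial U$, and then $a\circ f_n$ has no convergent subsequence.

By Cauchy's estimate, $(1-|z|^2)|f'(z)|$ is uniformly bounded at the points where $f(z)\in U'$. So the Euclidean distance from $x$, truncated at a small constant and extended by that constant, is Lipschitz for $d_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kob} (1)]
By Lemma \ref{lem:dist}, it suffices to show that the degenerate points are not Zariski dense. Let $X'$ be the closure of $a(X)$ in $A$, and put $N=\dim X$.

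There is a closed $W\subset X'$ with $\dim W\le N-2$ outside which $a$ is affine and quasi-finite. Indeed, the infinite fibres lie over a set of dimension at most $N-2$. Away from this set, $X$ is open in a variety finite over $X'$. Outside a further set of dimension at most $N-2$, the complement of $X$ there is locally the zero set of one function.

For each semi-abelian subvariety $B\ne0$, define a closed set $Z_B\subsetneq X$ as follows. If $X'$ is not $B$-invariant, put $Z_B=a^{-1}(\{x\in A;\ x+B\subset X'\})$.

Suppose that $X'$ is $B$-invariant. Then $X'/B$ has a dense open subset with two properties. Over it, all components of the geometric fibres of $X\to X'/B$ have dimension $\dim B$ and are of log general type. Moreover, the fibres of $W$ over it have dimension at most $\dim B-2$. For the first property, write a multiple of the log canonical divisor on a log resolution as ample plus effective, and restrict to the general fibre. Let $Z_B$ be the complement of the inverse image of this open subset.

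Enumerate the groups as $B_1,B_2,\dots$. Take a non-empty affine open $X_0\subset X\setminus a^{-1}(W)$ and non-zero $\phi_j\in\C[X_0]$ vanishing on $Z_{B_j}\cap X_0$.

Suppose that the degenerate points are Zariski dense. For each $n$, choose a degenerate $x_n\in X_0$ with $\phi_1(x_n)\cdots\phi_n(x_n)\ne0$. There are $t_n\in[1/2,1)$ and discs, with centres tending to $x_n$, whose lifts have bounded centres and are arbitrarily large on $D(t_n)$. Choose one such disc $f_n$, with lift $G_n$, for which $\log\max_{D(t_n)}|G_n|$ exceeds all of the following:
$$n,\qquad 2/(1-t_n),\qquad|G_n(0)|,\qquad|\phi_j(f_n(0))|^{-1}\quad(j\le n),$$
and the moduli at $f_n(0)$ of a fixed finite set of generators of $\C[X_0]$.

Section \ref{sec:gen} gives an adapted pair $(r,\ell)$ in which $\ell$ exceeds these numbers too. All functions in $\C[X_0]$ are then moderate at $f(0)$. Those which are negligible there form a prime ideal, which contains no $\phi_j$. The corresponding point $x_0$ satisfies the hypotheses of Proposition \ref{pro:mp} and lies in no $Z_B$.

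Let $B$ and $Y$ be given by that proposition. By its assertion (2), $Y\not\subset(Z_B)_k$. By (1), $h+B_k\subset X'_k$, so $X'$ must be $B$-invariant. Thus $Y$ is a component of a fibre over the open subset chosen above. It is of log general type, and $W_k$ contains no divisor of $h+B_k$. This contradicts (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kob} (2)]
Suppose that $x$ is degenerate. After passing to a subsequence we have an adapted pair. Apply Proposition \ref{pro:mp} with $W=\emptyset$ and $x_0=x$. We obtain a positive-dimensional $Y\subset X_k$ which is not of log general type.

If $x\notin\Sp(X)$, then $Y\not\subset\Sp(X)_k$. A geometric component of $Y$ is defined over a finitely generated extension of a countable field of definition of $X$ and $\Sp(X)$. Embedding this extension in $\C$, we contradict the definition of $\Sp(X)$. Hence all degenerate points lie in $\Sp(X)$, and Lemma \ref{lem:dist} applies.

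For tautness, suppose that the second alternative fails for $f_n$. After taking a subsequence and composing with a convergent sequence of automorphisms, we have $f_n(0)\to x\notin\Sp(X)$, and the lifts $G_n$ converge. Take $u\in\Gamma$ as in Step 2 of Section \ref{sec:mp}, with $u(x)\ne0$.

The holomorphic functions $u(f_n)$ are locally bounded, and we may assume that they converge. The limit does not vanish at $0$. For each $\gamma\in\Gamma$, some $(u^m\gamma)(f_n)$ is locally bounded, so $\gamma(f_n)$ is locally bounded by the maximum principle. Since $a$ is affine, $X$ has affine coordinates of the form $\gamma/\sigma^m$ over each affine open set $\{\sigma\ne0\}\subset A$. Therefore $f_n$ has a subsequence converging in $\Hol(\D,X)$.
\end{proof}

\section{Proof of Theorem \ref{thm:ex}}\label{sec:ex}

Let $a$ be the projection to $\mathbb G_m^3$ of the double covering
$$X=\{(x,y,w,t)\in\mathbb G_m^3\times\C;\ t^2=(x-1)y^2+w-1\}.$$
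We identify $\D$ conformally with the rectangle
$$\Omega=\{-1/40<\operatorname{Re}z<2,\ |\operatorname{Im}z|<1/40\}.$$
For large $n$, put $m=\lfloor\log_3n\rfloor$ and
$$x_n=2\exp(z^m),\qquad y_n=e^{-10nz}.$$
On $|z|\le1/2$, the function $x_n-1$ has a holomorphic square root, bounded by $3$ and equal to $1$ at $0$. Let $p_n$ be its Taylor polynomial of degree $n$, and put
$$w_n=1+y_n^2(p_n^2-x_n+1),\qquad t_n=y_np_n.$$

On $\Omega\cap\{|z|\le1/4\}$, we have $p_n^2-x_n+1=O(2^{-n})$ and $|y_n|^2\le e^{n/2}$. On the rest of $\Omega$, we have $\operatorname{Re}z>1/5$ and $|z|\le3$. So there $p_n^2-x_n+1=O(36^n)$ and $|y_n|^2\le e^{-4n}$. As $e^{1/2}<2$ and $36<e^4$, we get $w_n\to1$ uniformly on $\Omega$. Thus $f_n=(x_n,y_n,w_n,t_n)$ maps $\Omega$ into $X$ for large $n$. All these maps send the segment $[-i/80,i/80]$ into one compact subset of $X$.

The logarithmic derivative of $x_n^jy_n^kw_n^l$ is $jmz^{m-1}-10kn+o(1)$, locally uniformly on $\Omega$. If it is locally bounded along a subsequence, then $z=0$ gives $k=0$, and $z=3/2$ gives $j=0$. Hence every $B$ as in the theorem contains $\mathbb G_m^2\times\{1\}$.

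A lift of a translate of $\Exp:\mathfrak b\to B$ would therefore give an entire square root of $(e^u-1)e^{2v}+w_0-1$, for some $w_0$. This function has zeros, and its derivative in $u$ never vanishes. So it has no square root. \qed

\appendix
\section{Semi-abelian varieties}\label{sec:app}

A semi-abelian variety has only countably many semi-abelian subvarieties \cite[Cor. 5.1.9]{NW}. We use the following facts from the theory of torus embeddings. They are proved in \cite[Appendix A and Lemma 12.7]{Y}, independently of the analytic part of that paper.
\begin{itemize}
\item[(A1)] Finitely many equivariant compactifications are dominated by one smooth projective equivariant compactification $\overline A$. Such an $\overline A$ comes from a fan and has finitely many orbits. Its boundary $\partial A$ has simple normal crossings, and the invariant one-forms trivialize $\Omega^1_{\overline A}(\log\partial A)$.
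\item[(A2)] The isotropy group $I$ of a point $x\in\overline A$ is a torus, and an invariant neighbourhood of the orbit of $x$ retracts equivariantly onto that orbit. In particular, if $x_n\in A$ tends to $x$, then $\varpi_I(x_n)$ converges.
\item[(A3)] For a Zariski closed $Z\subsetneq A$, there is a smooth projective $\overline A$ in which $\overline Z$ contains no orbit.
\end{itemize}
Assertion (A3) also holds for $Z\subsetneq A_k$, where $k\supset\C$ is any field. Indeed, a field of definition of $Z$ embeds in $\C$ over a countable field of definition of $A$, and the compactification depends only on a fan.

\begin{lem}\label{lem:theta}
Let $\overline A\subset\mathbb P^\nu$ be as in (A1). There are entire functions $\theta_0,\dots,\theta_\nu$ on $\mathfrak a$ and a constant $c$ such that $\Exp v=[\theta_0(v):\dots:\theta_\nu(v)]$ and
$$\bigl|\log\|\theta(v)\|\bigr|\le c(1+|v|^2),\qquad\operatorname{dist}(\Exp v,\partial A)\ge e^{-c(1+|v|)}.$$
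\end{lem}

\begin{proof}
The invariant vector fields are smooth on $\overline A$. So translation by $\Exp(-v)$ has Lipschitz constant at most $e^{c|v|}$. It preserves $\partial A$, which gives the second estimate.

Let $A_0$ be the abelian quotient of $A$. The map $\operatorname{Pic}A_0\to\operatorname{Pic}A$ is onto. Hence $\OO(1)$ is the pull-back of a line bundle $L_0$ on $A_0$, twisted by a divisor supported on $\partial A$. By the Appell--Humbert theorem, the pull-back of $L_0$ to $\mathfrak a$ has a zero-free section $e$ with $\bigl|\log\|e\|\bigr|\le c(1+|v|^2)$. The metrics of $L_0$ and $\OO(1)$ on $A$ agree up to a power of the distance to $\partial A$. Divide the homogeneous coordinates by $e$.
\end{proof}

\begin{lem}\label{lem:forms}
There are a dense open $A^\circ\subset A$ and units $\phi_1,\dots,\phi_m$ on $A^\circ$ such that every invariant one-form $\omega$, as a function on $TA^\circ$, satisfies a homogeneous monic equation over $\C[d\log\phi_1,\dots,d\log\phi_m]$.
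\end{lem}

\begin{proof}
Near each point of $\overline A$, the bundle $\Omega^1(\log\partial A)$ has a frame consisting of logarithmic differentials of rational functions. By compactness, finitely many such functions satisfy $|\omega|\le c\max_i|d\log\phi_i|$ on $TA^\circ$, where $A^\circ$ is the set on which they are all units.

This inequality persists on the closure of the image of
$$(d\log\phi_1,\dots,d\log\phi_m,\omega):TA^\circ\to\C^{m+1},$$
which is an algebraic cone. So the cone meets the last coordinate axis only at $0$. The homogeneous Nullstellensatz gives the equation.
\end{proof}

\end{document}
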